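\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dc}{d_{\mathrm{cond}}}
\newcommand{\dks}{d_{\mathrm{KS}}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\begin{document}

\title{The Kesten--Stigum Barrier for Counting, Sampling,\\ and Finding Colorings of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the conjectured hardness of planted problems forces hardness, against all efficient algorithms, on sparse \ER{} graphs in which nothing is planted. Suppose that detecting a planted coloring below the Kesten--Stigum threshold takes exponential time. Then, whenever condensation precedes that threshold, the condensation point is exactly where approximating the antiferromagnetic Potts partition function stops being tractable. Under the same assumption, sampling a proper coloring is exponentially hard on an interval of degrees where counting is easy. We also show that any constant-factor improvement on greedy coloring would beat exhaustive search for planted independent sets by an exponential factor. The reductions themselves are unconditional. They show that an algorithm for unplanted graphs finds a planted solution with exponentially small probability, and then amplify this by reverse hypercontractivity.
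\end{abstract}

\tableofcontents

\section{Introduction}

The $k$-colorings of a sparse random graph $G\sim\G(n,d/n)$ go through several phase transitions as $d$ grows. For large $k$, they shatter into exponentially many clusters near $d=k\log k$ \cite{ACO}. At the \emph{condensation threshold} $\dc\approx 2k\log k$ their number falls exponentially below its expectation \cite{CKPZ}, and at most an additive constant later they disappear. Much further out is the \emph{Kesten--Stigum threshold} $\dks=(k-1)^2$, below which no efficient algorithm is believed to distinguish $G$ from a graph with a planted coloring \cite{DKMZ}. Banks and Trevisan \cite{BT} supported this belief by showing that the vector chromatic number refutes $k$-colorability only when $d\gtrsim4\dks$.

The Kesten--Stigum conjecture implies at once that refutation is hard, since a refutation algorithm is also a distinguisher. It has no such obvious bearing on the tasks of finding, sampling, or counting the colorings of $G$ itself. A greedy algorithm finds a coloring with about $d/\log d$ colors, twice the optimum, and the problem of improving this constant goes back to \cite{GM,Karp}. Galanis and Zhang \cite{GZ} recently showed how to sample with that many colors. Counting remains easy for longer. For every $d<\dc$, the small subgraph conditioning arguments of \cite{CEJKK,CKM} show that short cycle counts determine the answer up to a factor $1+o(1)$, with high probability. The lower bounds we know of for these tasks apply to restricted families of algorithms, such as local, low-degree, or stable ones \cite{GS,RV,Wein,HPP}; see \cite{masked} for a recent account. Our purpose is to derive lower bounds for arbitrary algorithms from the hardness of planted problems.

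Fix $k\ge3$ and a rational $\theta\in(0,1]$. Give $\sigma\in[k]^n$ weight $(1-\theta)^j$ if it has $j$ monochromatic edges in $G$. Write $Z(G)$ for the total weight and $\mu_G$ for the associated probability measure. When $\theta=1$ these are the number of proper colorings and the uniform measure on them, and $\theta<1$ is the Potts antiferromagnet. Put
\[
\psi(a,a')=\frac{1-\theta\,\1[a=a']}{1-\theta/k}.
\]
In the \emph{planted model} of degree $d$, we draw $\sigma\in[k]^n$ uniformly and include each edge $uv$ independently with probability $\frac dn\psi(\sigma_u,\sigma_v)$. An algorithm \emph{detects at degree $d$} if it tells this graph from $\G(n,d/n)$ with error probability $o(1)$. The Kesten--Stigum threshold is $\dks=(k/\theta-1)^2$, and $\dc$ is defined by Theorem \ref{thm:cond} below. We have $\dc<\dks$ when $k\ge5$ and $\theta$ is equal or close to $1$ \cite{BMNN,CKPZ}.

\begin{conjecture}[Kesten--Stigum conjecture \cite{DKMZ}]\label{conj}
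Let $D<\dks$. \emph{Polynomial form:} no randomized polynomial-time algorithm detects at degree $D$. \emph{Exponential form:} for some $\gamma>0$, no randomized algorithm running in time $O(e^{\gamma n})$ does.
\end{conjecture}

\noindent The exponential form is the one predicted by statistical physics. It is supported by lower bounds against polynomials of nearly linear degree \cite{BBKMW}.

\begin{theorem}\label{thm:main}
Suppose $\dc<\dks$, and let $G\sim\G(n,d/n)$.
\begin{enumerate}
\item[(a)] Assume the exponential form of Conjecture \ref{conj}, and let $\theta<1$ and $d^*>\dc$. No algorithm running in time $e^{o(n)}$ can, for every fixed $\epsilon>0$ and $d\in(\dc,d^*)$, compute $Z(G)$ to within a factor $1\pm\epsilon$ with high probability.
\item[(b)] Assume the polynomial form, and let $\theta\le1$ and $d^*>\dc$. No polynomial-time algorithm computes $Z(G)$ to within a factor $2$ with failure probability at most $n^{-5}$ for all $d\le d^*$.
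\item[(c)] Assume the exponential form, and let $\theta\le1$. There are $\epsilon,\gamma>0$ such that, for every $d\in(\dc-\epsilon,\dc)$, no algorithm running in time $e^{\gamma n}$ samples within total variation distance $1/2$ of $\mu_G$ with probability at least $1/2$ over $G$.
\end{enumerate}
\end{theorem}

\noindent Part (a) is sharp, since the same task takes polynomial time for every $d<\dc$. Conditionally, then, condensation plays the role for counting on random graphs that tree uniqueness plays for the hard-core model in the worst case \cite{Weitz,Sly}. The algorithms it rules out are allowed to fail on typical planted graphs, which above $\dc$ are exponentially rare under $\G(n,d/n)$. Part (c) separates sampling from counting, two tasks that are equivalent in the worst case for self-reducible problems \cite{JVV}.

For finding colorings we reduce from the problem with a single planted color class. Let $\G(n,p,K)$ be $\G(n,p)$ with all edges deleted inside a uniformly random set of $K$ vertices, and put
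\[
s_0=\frac{n\log d}{d},\qquad N=\frac{n\log^2d}{d}.
\]
The greedy algorithm finds independent sets of size about $s_0$ in $\G(n,d/n)$, and the largest have size about $2s_0$. For any constant $C$, an independent set of the planted size $Cs_0$ can be found in time $\exp((\frac12+o_d(1))N)$ by listing all independent sets. We know of no algorithm that improves on the constant $\frac12$.

\begin{theorem}\label{thm:search}
Fix $c\in(1,2)$ and $\epsilon>0$. Let $C$ be sufficiently large, and then $d$ sufficiently large. Suppose an algorithm running in time $T$ finds an independent set of size at least $cs_0$ in $\G(n,d/n)$ with probability at least $1/2$. Then, for $K=\lceil Cs_0\rceil$, one can with high probability find an independent set of size $K$ in $\G(n,d/n,K)$ in time
\[
T\cdot\exp\left(\Big(\frac12-\frac{(c-1)^2}{2}+\epsilon\Big)N\right).
\]
\end{theorem}

\noindent The gain over exhaustive search begins exactly at the greedy value $c=1$.

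All of our hardness statements are conditional, and those for search need a quantitative hypothesis that we do not derive from Conjecture \ref{conj}. We do not settle the question in \cite{BT} of whether $4\dks$ is the true threshold for refutation.

\section{Roadmap and Results}

Normalize the weights by setting
\[
W_G(\sigma)=k^{-n}\prod_{uv\in E}\psi(\sigma_u,\sigma_v),\qquad
L(G)=\sum_\sigma W_G(\sigma)=\frac{Z(G)}{k^n(1-\theta/k)^{|E|}},
\]
and regard $W_G=L(G)\mu_G$ as a measure on $[k]^n$. For each color $a$, let $y^a(\sigma)\in\mathbb R^n$ have coordinates $\1[\sigma_v=a]-1/k$. The \emph{correlation} of a vector with a coloring, and the \emph{overlap} of two colorings, are
\[
\cor(x,\sigma)=\frac1n\Big(\sum_a\langle x,y^a(\sigma)\rangle^2\Big)^{1/2},\qquad
\ov(\sigma,\tau)=\Big(\sum_a\cor(y^a(\tau),\sigma)^2\Big)^{1/2}.
\]

Parts (a) and (c) of Theorem \ref{thm:main} follow from two unconditional results. The first says that an algorithm which points toward a heavy set of colorings of an unplanted graph can be turned into a detector.

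\begin{theorem}\label{thm:amp}
Fix $0<d_0<d_1<D$ and $\xi,\gamma>0$. There is $\delta>0$ with the following property. Let $B$ be a randomized algorithm that maps graphs to $[-1,1]^n$ in time $T$. Suppose that for some sequence $d=d_n\in[d_0,d_1]$ and $G\sim\G(n,d/n)$, the event
\[
W_G\{\sigma:\cor(B(G),\sigma)\ge\xi\}\ge e^{-\delta n}
\]
has probability bounded away from zero as $n\to\infty$. Then one can detect at degree $D$ in time $O(e^{\gamma n}T)$.
\end{theorem}

\noindent A change of measure shows that $B$ correlates with the planted coloring with probability about $e^{-\delta n}$. These successes could all come from an exponentially small set of graphs, and we are given only one graph. We therefore rerandomize a small part of it and use reverse hypercontractivity to show that this set is reached often enough.

The second result supplies heavy sets on both sides of $\dc$. The overlap $\xi$ does not shrink as $d\to\dc$, which matters because $\delta$ in Theorem \ref{thm:amp} depends on it.

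\begin{theorem}\label{thm:geom}
Suppose $\dc<\dks$. There is $\xi>0$ such that the following hold for $G\sim\G(n,d/n)$.
\begin{enumerate}
\item[(i)] Let $\theta<1$ and $\alpha_n(d)=\E\,\mu_G^{\otimes2}\{\ov\ge\xi\}$. For every $d^*>\dc$, we have $\liminf_n\int_{\dc}^{d^*}\alpha_n>0$.
\item[(ii)] Let $\theta\le1$. For every $\delta>0$ there is $\epsilon>0$ such that, if $d\in(\dc-\epsilon,\dc)$, then with high probability over $G$ and $\tau\sim\mu_G$,
\[
W_G\{\sigma:\ov(\sigma,\tau)\ge\xi\}\ge e^{-\delta n}.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{thm:search} follows the same plan, but its amplification must lose almost nothing in the exponent. We achieve this by hiding a small piece of the input in a fresh random graph and applying Shearer's inequality. Since some color class of a $k$-coloring has at least $n/k$ vertices, the theorem has the following consequence.

\begin{corollary}\label{cor:color}
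Let $b\in(0,\frac12]$. Suppose that for every $\epsilon>0$, all large $C$, and then all large $d$, the planted problem in Theorem \ref{thm:search} cannot be solved in time $e^{(b-\epsilon)N}$. Then for every $c>1+\sqrt{1-2b}$ and all large $d$, coloring $\G(n,d/n)$ with at most $d/(c\log d)$ colors requires exponential time.
\end{corollary}

\noindent Any $b>0$ gives a constant-factor gap between efficient colorings and optimal ones. If exhaustive search is optimal, so that $b=\frac12$, then the greedy factor of two is optimal. In that case so is the number of colors used by the sampler of \cite{GZ}, to first order. The argument also applies to dense graphs.

\begin{corollary}\label{cor:dense}
Fix $c\in(1,2)$ and $\epsilon>0$. Suppose a polynomial-time algorithm finds a clique of size at least $c\log_2n$ in $\G(n,1/2)$ with probability at least $1/2$. Then planted cliques of any size $K=\omega(\log n)$ can be detected in time $n^{(c-c^2/2+\epsilon)\log_2n}$.
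\end{corollary}

\noindent Suppose that planted clique requires time $n^{\Omega(\log n)}$, a form of the Strongish Planted Clique Hypothesis \cite{MRS}. Then there is $c<2$ for which no polynomial-time algorithm finds such cliques, or colors $\G(n,1/2)$ with $n/(c\log_2n)$ colors.

Several of our ingredients have precedents. Juels and Peinado \cite{JP} compared planted and unplanted cliques in order to transfer hardness in the opposite direction. Achlioptas and Coja-Oghlan \cite{ACO} transferred events of exponentially small probability between the two models. The closest reductions we know are those of Vyas and Williams \cite{VW}, which relate exponential-time algorithms for random and planted $k$-SAT. Embedding an instance in a larger random one to amplify success is used by Hirahara and Shimizu \cite{HS}.

\subsection{Optimality and the Shattered Phase}

The hypothesis $\dc<\dks$ is needed for our approach, since otherwise there is no regime in which detection is possible but conjecturally hard. Theorem \ref{thm:main}(a) says that no algorithm handles any interval immediately above $\dc$; it does not establish hardness at each individual larger degree. For proper colorings we obtain only part (b), because a single edge can destroy almost all of them. Finally, part (c) covers only the top of the shattered phase. Corollary \ref{cor:color} covers the rest for large $k$, under its quantitative hypothesis with $b=\frac12$.

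\begin{question}
Does Conjecture \ref{conj} alone imply that sampling is hard throughout the shattered phase?
\end{question}

\section{Proofs}

\subsection{Notation and Planted Model Preliminaries}

Asymptotics are in $n$, and implicit constants may depend on the other fixed parameters. Average degrees are bounded by a constant, so in both models there are $O(n)$ edges with high probability. Constants used by an algorithm may be taken rational.

We rely on two published results. The first is from \cite{CKPZ}, with the exponential bound for hard constraints given in \cite{CKM}. It is stated there in terms of $Z$ and $k^n(1-\theta/k)^{dn/2}$; the form below follows because $|E|$ is exponentially concentrated.

\begin{theorem}[Condensation]\label{thm:cond}
There is $\dc=\dc(k,\theta)>0$ such that the following hold for $G\sim\G(n,d/n)$. If $d<\dc$, then $\frac1n\log L(G)\to0$ in probability. If $d>\dc$, there is $\zeta>0$ with $\P[L(G)\ge e^{-\zeta n}]\le e^{-\zeta n}$ for all large $n$.
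\end{theorem}

On a finite product probability space, let $U_\eta f(x)$ be the expectation of $f$ after each coordinate of $x$ is independently resampled with probability $\eta$.

\begin{theorem}[Mossel, Oleszkiewicz, Sen \cite{MOS}]
If $f>0$, $t'<t<1$, and $1-\eta\le(1-t)/(1-t')$, then $\|U_\eta f\|_{t'}\ge\|f\|_t$.
\end{theorem}

\noindent Take $t=-t'=\eta/2$ and apply Markov's inequality. After passing to a limit, we get for every $f\ge0$ with $\E f>0$ and every $\lambda>0$ that
\begin{equation}\label{eq:rh}
\P[U_\eta f\le\lambda]\le\lambda^{\eta/2}\big/\,\E f^{\eta/2}.
\end{equation}

Put $\kappa=\theta/(1-\theta/k)\le3/2$, so that $\dks=k^2/\kappa^2$. We have $1-\theta\le\psi\le3/2$ and
\begin{equation}\label{eq:psi}
\psi(\sigma_u,\sigma_v)-1=-\kappa\big(\1[\sigma_u=\sigma_v]-1/k\big)=-\kappa\sum_ay^a_u(\sigma)y^a_v(\sigma).
\end{equation}
Hence for $x\in[-1,1]^n$,
\begin{equation}\label{eq:quad}
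\sum_{u<v}\big(\psi(\sigma_u,\sigma_v)-1\big)x_ux_v=-\frac\kappa2n^2\cor(x,\sigma)^2+O(n).
\end{equation}
The function $\cor(\cdot,\sigma)$ is a seminorm, and $\cor(x,\sigma)\le\|x\|_1/n\le\|x\|_2/\sqrt n$. Its value at the all-ones vector is the \emph{imbalance} $\imb(\sigma)$, the Euclidean distance of the color frequencies from uniform.

\begin{lemma}\label{lem:lr}
Write $P_d(G,\sigma)$ for the planted law and $Q_d(G)$ for the law of $\G(n,d/n)$. If $G$ has $O(n)$ edges, then
\[
P_d(G,\sigma)=Q_d(G)\,W_G(\sigma)\exp\Big(\frac{\kappa d}2n\imb(\sigma)^2+O(1)\Big).
\]
Under $Q_d$ we have $\E W_G(\sigma)=k^{-n}\exp(-\frac{\kappa d}2n\imb(\sigma)^2+O(1))$, and so $\E L=O(1)$.
\end{lemma}

\begin{proof}
Let $p=d/n$. The last factor in the first identity is the product over non-edges of $(1-p\psi)/(1-p)=\exp(-p(\psi-1)+O(p^2))$. For the second, $\E W_G(\sigma)=k^{-n}\prod_{u<v}(1+p(\psi-1))$. In both cases apply \eqref{eq:quad} to the all-ones vector.
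\end{proof}

Let $\Delta(\sigma,\tau)$ be the $k\times k$ matrix with entries $\frac1n|\sigma^{-1}(a)\cap\tau^{-1}(a')|-k^{-2}$, and $\|\Delta\|\le1$ its Frobenius norm. The overlap is the norm of $\Delta$ after centering its rows and columns. Thus $\ov(\sigma,\tau)\le\|\Delta\|$, and also $\imb(\sigma)^2\le k\|\Delta\|^2$. The next lemma is the local part of the usual second moment calculation \cite{AN,BMNN}, and is where $\dks$ enters.

\begin{lemma}\label{lem:gap}
Fix $\bar d<\dks$. There are $\xi,c_0>0$ such that, uniformly in $d\le\bar d$, the sum
\[
\Sigma_G=\sum_{\sigma,\tau:\ \ov(\sigma,\tau)<\xi}W_G(\sigma)W_G(\tau)\,e^{c_0n\|\Delta(\sigma,\tau)\|^2}
\]
has expectation $O(n^{k^2})$ under $Q_d$.
\end{lemma}

\begin{proof}
By \eqref{eq:psi}, summing over ordered pairs,
\[
\frac1{n^2}\sum_{u,v}\big(\psi(\sigma_u,\sigma_v)\psi(\tau_u,\tau_v)-1\big)=\kappa^2\ov(\sigma,\tau)^2-\kappa\imb(\sigma)^2-\kappa\imb(\tau)^2.
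\]
It follows that $\E W_G(\sigma)W_G(\tau)\le k^{-2n}\exp(An\ov(\sigma,\tau)^2+O(1))$, where $A=\bar d\kappa^2/2<k^2/2$.

There are $O(n^{k^2})$ possible values of $\Delta$. Each arises from at most $k^{2n}e^{-nI(\Delta)}$ pairs, where $I(\Delta)$ is the relative entropy of the joint color frequencies from uniform. It therefore suffices to arrange that
\[
I(\Delta)\ge A\ov^2+c_0\|\Delta\|^2\qquad\text{whenever }\ov<\xi.
\]
Choose $c_0\le1/4$ with $A+c_0<k^2/2$. Since $I(\Delta)\sim\frac{k^2}2\|\Delta\|^2$ as $\Delta\to0$, the inequality holds when $\|\Delta\|\le r$, for some $r>0$. For $\|\Delta\|>r$ it follows from Pinsker's bound $I(\Delta)\ge\frac12\|\Delta\|^2$, provided that $A\xi^2\le r^2/4$.
\end{proof}

\subsection{Theorem \ref{thm:amp}: Reverse Hypercontractivity}

We may decrease $\gamma$ freely. Let $\eta\le\xi/4$ be a small constant, chosen below, and put $\delta=\eta^2/4$. Rounding $d$ down to a multiple of $1/n$ changes $Q_d$ by $o(1)$ in total variation, so we may assume that $d$ is such a multiple.

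\paragraph{The detector.} Place each edge of the input in $G_1$ with probability $d_1/D$, and otherwise in $G_2$. For each multiple $d\le d_1$ of $1/n$, form $G^{(d)}$ by keeping each edge of $G_1$ with probability $d/d_1$. Then perform $\lceil e^{\gamma n/2}\rceil$ independent trials of the following kind.
\begin{enumerate}
\item Choose a set $R$ containing each vertex independently with probability $\eta$.
\item Starting from $G^{(d)}$, resample every pair that meets $R$, and every other pair with probability $\eta$. A resampled pair becomes an edge with probability $d/n$.
\item Run $B$ on the result, and add its output to a list.
\end{enumerate}
Finally, give each listed vector $x$ the score
\[
\sum_{u<v}\Big(\1[uv\in G_2]-\frac{D-d_1}n\Big)x_ux_v .
\]
Answer ``planted'' if some score is below $-tn$, where $t=\kappa(D-d_1)\xi^2/16$. The running time is $O(e^{\gamma n}T)$.

\paragraph{The list contains a correlated vector.} Suppose the input is planted with coloring $\sigma$, and let $d$ be the degree in the hypothesis. Then $(G^{(d)},\sigma)\sim P_d$. Let $f(G,\sigma')$ be the probability that $\cor(B(G),\sigma')\ge\xi$. The hypothesis and Lemma \ref{lem:lr} give $\E_{P_d}f=\Omega(e^{-\delta n})$. For large $n$, the set
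\[
\mathcal S=\{\sigma':\E_{P_d}[f\mid\sigma']\ge e^{-2\delta n}\}
\]
therefore contains at least an $e^{-2\delta n}$ fraction of $[k]^n$. By the bounded differences inequality, the Hamming distance from $\sigma$ to $\mathcal S$ has mean at most $\sqrt\delta\,n=\eta n/2$, and is at most $\eta n$ with high probability. Condition on such a $\sigma$. Fix a nearest $\sigma'\in\mathcal S$, and let $R^*$ be the set on which the two differ.

Let $H$ be the subgraph of $G^{(d)}$ induced outside $R^*$. Its law is a product measure, the same one it would have if $\sigma'$ had been planted. Let $g(H)$ be the mean of $f(\cdot,\sigma')$ when the pairs meeting $R^*$ are filled in according to the model planted with $\sigma'$. Then $g\le1$ and $\E g\ge e^{-2\delta n}$, so \eqref{eq:rh} gives
\[
\P[U_\eta g(H)\le e^{-2\eta n}]\le e^{-\eta^2n+2\delta n}=o(1).
\]

Consider an ideal trial in which $R=R^*$ and resampled pairs follow the model planted with $\sigma'$. It produces $x$ with $\cor(x,\sigma')\ge\xi$ with probability $U_\eta g(H)$. Compare this with a real trial conditioned on $R=R^*$. For one resampled pair, the $\chi^2$-divergence of the ideal law from the real one is at most $2d/n$, because $|\psi-1|\le1$. The likelihood ratio of all the resampling choices thus has second moment at most
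\[
(1+2d/n)^{|R^*|n}(1+2\eta d/n)^{n^2/2}\le e^{3D\eta n}.
\]
By Cauchy--Schwarz, with high probability over $H$, each real trial succeeds with probability at least
\[
\P[R=R^*]\,e^{-4\eta n}e^{-3D\eta n}\ge\big(\eta^\eta(1-\eta)e^{-(4+3D)\eta}\big)^n .
\]
Choose $\eta$ so that this exceeds $e^{-\gamma n/4}$. With high probability some trial succeeds, and its output satisfies $\cor(x,\sigma)\ge\xi-2\eta\ge\xi/2$.

\paragraph{The scores are accurate.} Condition on $\sigma$, on $G_1$ with its $O(n)$ edges, and on the list. Pairs outside $G_1$ lie in $G_2$ independently with probability $\frac{D-d_1}n\psi(\sigma_u,\sigma_v)+O(n^{-2})$. By \eqref{eq:quad}, the vector just found has expected score at most $-2tn+O(1)$. If the input is unplanted, the same calculation with $\psi\equiv1$ shows that every expected score is $O(1)$.

By Bernstein's inequality, a given score deviates from its mean by $tn/2$ with probability at most $2e^{-\gamma_0n}$, where $\gamma_0>0$ depends only on $t$ and $D$. Taking $\gamma\le\gamma_0$ at the outset, a union bound over the $O(ne^{\gamma n/2})$ listed vectors finishes the proof. \qed

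\subsection{Theorem \ref{thm:geom}: Overlaps Near Condensation}

Fix $\bar d\in(\dc,\dks)$, and take $\xi$ and $c_0$ from Lemma \ref{lem:gap}.

\paragraph{Part (i).} We may assume $d^*\le\bar d$. Let $F_n(d)=-\frac1n\E\log L(G)$, and define
\[
M=\frac1n\,\E_{\sigma\sim\mu_G}\sum_ay^a(\sigma)y^a(\sigma)^{\mathsf T}.
\]
This matrix is positive semidefinite with $\tr M\le1$, and its entries lie in $[-1/n,1/n]$. By \eqref{eq:psi}, for each non-edge $uv$,
\begin{equation}\label{eq:ratio}
\frac{L(G+uv)}{L(G)}=1-\kappa nM_{uv}\in[1-\theta,3/2].
\end{equation}
Differentiating in the edge probability gives
\[
F_n'(d)=-\frac1{n^2(1-d/n)}\,\E\sum_{uv\notin E}\log(1-\kappa nM_{uv}).
\]
In particular the $F_n$ are uniformly Lipschitz. Since $|\log L|=O(|E|)$, Theorem \ref{thm:cond} implies that $F_n(\dc)\to0$ and $\liminf F_n(d^*)>0$.

On the range in \eqref{eq:ratio}, $-\log(1-z)\le z+O(z^2)$. Moreover $\frac1n\sum_{u,v}M_{uv}=\mu_G[\imb^2]$ and $\sum_{u,v}M_{uv}^2=\mu_G^{\otimes2}[\ov^2]$, where brackets denote averages. So for some constant $C_1$,
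\[
F_n'(d)\le C_1\,\E\,\mu_G^{\otimes2}\big[\|\Delta\|^2\big]+O(1/n).
\]
Pairs with $\ov\ge\xi$ contribute at most $\alpha_n(d)$ to this expectation. For the others, Jensen's inequality gives
\[
c_0n\,\mu_G^{\otimes2}\big[\|\Delta\|^2\1[\ov<\xi]\big]\le\log\Big(1+\frac{\Sigma_G}{L^2}\Big)\le2\log\big(L+\sqrt{\Sigma_G}\big)-2\log L.
\]
By Lemmas \ref{lem:lr} and \ref{lem:gap}, the right side has expectation at most $O(\log n)+2nF_n(d)$. Therefore, uniformly in $d\le\bar d$,
\[
F_n'\le C_1\alpha_n+\frac{2C_1}{c_0}F_n+o(1).
\]
If $\int_{\dc}^{d^*}\alpha_n\to0$ along a subsequence, Gr\"onwall's inequality gives $F_n(d^*)\le o(1)$ along it. This is a contradiction.

\paragraph{Part (ii).} Write $\Gamma_G(\tau)=W_G\{\sigma:\ov(\sigma,\tau)\ge\xi\}$. Let
\[
\epsilon=\min\{\delta/2,\ 1/3,\ \bar d-\dc,\ \dc/2\},\qquad d'=\dc+\epsilon,
\]
and take $\zeta$ from Theorem \ref{thm:cond} at degree $d'$. For $G'\sim\G(n,d'/n)$, put
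\[
Y'=W_{G'}\{\tau:\Gamma_{G'}(\tau)\le1\}.
\]
Splitting pairs according to their overlap shows that $Y'^2\le\Sigma_{G'}+L(G')$, so $\E Y'^2=O(n^{k^2})$. Also $Y'\le L(G')$. By Theorem \ref{thm:cond} and Cauchy--Schwarz, for large $n$,
\[
\E Y'\le e^{-\zeta n}+\big(e^{-\zeta n}\,\E Y'^2\big)^{1/2}\le e^{-\zeta n/3}.
\]

Now let $d\in(\dc-\epsilon,\dc)$. Obtain $G'$ from $G\sim\G(n,d/n)$ by adding a set $E'$ that contains each non-edge with probability $q=(d'-d)/(n-d)$. Restrict to $G$ with at most $dn$ edges, and put
\[
Y=W_G\{\tau:\Gamma_G(\tau)<e^{-\delta n},\ \imb(\tau)^2\le\zeta/12\}.
\]
Fix $\tau$ counted by $Y$. If $|E'|\le2\delta n$, then $\Gamma_{G'}(\tau)\le(3/2)^{2\delta n}e^{-\delta n}\le1$. By \eqref{eq:quad},
\[
\E_{E'}\prod_{uv\in E'}\psi(\tau_u,\tau_v)=\exp\Big(-\frac\kappa2qn^2\imb(\tau)^2+O(1)\Big)=\Omega(e^{-\zeta n/12}).
\]
Under the law of $E'$ tilted by this product, the mean of $|E'|$ is at most $(\frac32+o(1))\epsilon n\le\delta n$. So at least half of the last expectation comes from $|E'|\le2\delta n$. It follows that $\E[Y'\mid G]=\Omega(e^{-\zeta n/12})\,Y$, and hence $\E Y=O(e^{-\zeta n/4})$.

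By Lemma \ref{lem:lr}, the colorings with $\imb(\tau)^2>\zeta/12$ also have exponentially small expected weight. Thus $W_G\{\tau:\Gamma_G(\tau)<e^{-\delta n}\}=e^{-\Omega(n)}$ with high probability. Since $d<\dc$, we have $L(G)=e^{o(n)}$ with high probability, and dividing proves the claim. \qed

\subsection{Theorem \ref{thm:main}}

For parts (a) and (c), fix $\dc<d_1<D<\dks$ and $d_0=\dc/2$. Choose $\gamma>0$ so that no algorithm detects at degree $D$ in time $O(e^{3\gamma n})$, and take $\xi\le1$ from Theorem \ref{thm:geom}.

\paragraph{Sampling.} Let $\delta$ be given by Theorem \ref{thm:amp} for correlation $\xi/\sqrt k$. Let $\epsilon\le\dc/2$ be given by Theorem \ref{thm:geom}(ii) for $\delta/2$. Suppose that a sampler as in (c) exists. With probability at least $1/4-o(1)$, its output $\tau$ has $\Gamma_G(\tau)\ge e^{-\delta n/2}$.

Every $\sigma$ counted by $\Gamma_G(\tau)$ has $\cor(y^a(\tau),\sigma)\ge\xi/\sqrt k$ for some color $a$, and one color accounts for at least a $1/k$ fraction of the weight. So the algorithm that returns $y^a(\tau)$ for a random $a$ satisfies the hypothesis of Theorem \ref{thm:amp}. We obtain a detector running in time $O(e^{3\gamma n})$, a contradiction. This proves (c).

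\paragraph{Counting with high probability.} Put $\nu=\xi/(8\sqrt k)$, and let $\delta$ be given by Theorem \ref{thm:amp} for correlation $\nu^2/2$. Suppose that a counting algorithm as in (a) exists.

Adding an edge multiplies $L$ by at least $1-\theta$. Comparing with a degree just below $\dc$, we may therefore decrease $d^*$ so that $d^*\le d_1$ and $L(G)\ge e^{-\delta n/2}$ with high probability for every $d\in(\dc,d^*)$. By Theorem \ref{thm:geom}(i), there is $\alpha>0$ such that, for large $n$ and uniformly random $d\in(\dc,d^*)$,
\begin{equation}\label{eq:alpha}
\mu_G^{\otimes2}\{\ov\ge\xi\}\ge\alpha
\end{equation}
holds with probability at least $\alpha$. Set $\beta=\alpha\xi^2/24$.

We first estimate $M$. Adding a random non-edge changes the law of $G$ by $o(1)$ in total variation. So with high probability the counting algorithm is accurate on $G$ and on all but $o(n^2)$ of the graphs $G+uv$. Use \eqref{eq:ratio} to estimate $M_{uv}$ at each non-edge, clip the estimates to $[-1/n,1/n]$, and put zeros elsewhere. If the accuracy $\epsilon$ is a small enough constant, the resulting symmetric matrix $\hat M$ has $\|\hat M-M\|_F\le\beta$ with high probability, for each $d\in(\dc,d^*)$.

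By dominated convergence and averaging, there is a degree $d_n\in(\dc,d^*)$ at which this estimate, the bound $L\ge e^{-\delta n/2}$, and \eqref{eq:alpha} hold together with probability at least $\alpha/2$. We work on that event.

Let $\Pi$ project onto the eigenvectors of $\hat M$ with eigenvalue at least $2\beta$. Its rank is at most $\beta^{-2}$, since $\|\hat M\|_F\le1$. The complementary projection satisfies $\|\Pi^\perp M\Pi^\perp\|_{\mathrm{op}}\le3\beta$, so
\[
\mu_G^{\otimes2}\Big[\sum_a\cor(\Pi^\perp y^a(\tau),\sigma)^2\Big]=\tr(\Pi^\perp M\Pi^\perp M)\le3\beta .
\]
By Markov's inequality, the bracketed sum exceeds $\xi^2/4$ with probability at most $\alpha/2$. Combining this with \eqref{eq:alpha} and the triangle inequality,
\[
\mu_G^{\otimes2}\Big\{\sum_a\cor(\Pi y^a(\tau),\sigma)^2\ge\xi^2/4\Big\}\ge\alpha/2 .
\]
Hence some vector $z=\Pi y^a(\tau)$, of norm at most $\sqrt n$, has
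\[
\mu_G\{\sigma:\cor(z,\sigma)\ge4\nu\}\ge\frac\alpha{2k}.
\]

Our algorithm $B$ draws $z'$ uniformly from the ball of radius $2\sqrt n$ in the range of $\Pi$. It returns the vector $x$ obtained by clipping the coordinates of $\nu z'/4$ to $[-1,1]$. The dimension is bounded, so $\|z'-z\|_2\le\nu\sqrt n$ with probability bounded away from zero. Also
\[
\|z'-(4/\nu)x\|_1\le\tfrac\nu4\|z'\|_2^2\le\nu n.
\]
When $z'$ is this close to $z$, the inequality $\cor(z,\sigma)\ge4\nu$ therefore implies $\cor(x,\sigma)\ge\nu^2/2$. These $\sigma$ have total weight at least $e^{-\delta n/2}\alpha/(2k)\ge e^{-\delta n}$. Theorem \ref{thm:amp} now gives a detector running in time $e^{\gamma n+o(n)}$, a contradiction. This proves (a).

\paragraph{Counting with small failure probability.} Here a likelihood ratio test suffices. Suppose that an algorithm as in (b) exists, and fix $D$ with $\dc<D<\min\{d^*,\dks\}$. Give each edge of a degree-$D$ input a uniform label in $[n]$, and let $G_j$ consist of the edges with label at most $j$. Then $G_j$ follows the same model as the input, at degree $jD/n$. Estimate every $L(G_j)$, and answer ``planted'' if some estimate exceeds $2n^2$.

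Suppose the input is unplanted. Since $\E L(G_j)=O(1)$, with high probability every $L(G_j)$ is at most $n^2$ and every estimate is accurate. The answer is then correct.

Suppose the input is planted. With high probability it has $O(n)$ edges and $\imb(\sigma)^2\le\sqrt{\log n}/n$. By Lemma \ref{lem:lr}, the law of $G_j$ restricted to this event is at most $n^{o(1)}L\cdot Q_{jD/n}$. Theorem \ref{thm:cond} then bounds the restricted probability of $L(G_n)\le n^3$ by $n^{3+o(1)}e^{-\zeta n}$. Since $L(G_0)=1$, with high probability there is a first $j\ge1$ with $L(G_j)>4n^2$.

With high probability each label is used $o(\log n)$ times, so $L(G_j)\le n^3$ at this step. The restricted probability that the algorithm fails at any step with $L(G_j)\le n^3$ is at most $n\cdot n^{3+o(1)}\cdot n^{-5}=o(1)$. The test therefore detects at degree $D$ in polynomial time, a contradiction. This proves (b). \qed

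\subsection{Theorem \ref{thm:search}: Nearly Lossless Amplification}

\begin{lemma}\label{lem:list}
Fix $\eta\in(0,1)$. Let $p\le1/2$, $s\to\infty$, and $4s/\eta^2\le K\le n$, and put $X=\binom ns(1-p)^{\binom s2}$. Suppose that $A$ finds an independent set of size $s$ in $\G(n,p)$ with probability at least $1/2$. Given $\G(n,p,K)$, one can use
\[
n^3\big\lceil(2X)^{1+\eta}e^{\eta ps^2}\big\rceil
\]
calls to $A$ to produce a list that, with high probability, contains the set $S$ of the $s$ lowest-numbered planted vertices.
\end{lemma}

\begin{proof}
By relabeling its input at random, we may assume that $A$ treats all vertices symmetrically. For each $h\in[n]$, perform $n^2\lceil(2X)^{1+\eta}e^{\eta ps^2}\rceil$ trials. A trial resamples each pair inside $[h]$ with probability $\eta$, and resamples every other pair. Resampled pairs become edges with probability $p$. The trial then runs $A$ and lists its output.

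Condition on the planted set, and consider $h=\max S$. With high probability $h/n\le2s/K\le\eta^2/2$. Let $P$ be the law of $\G(n,p)$ conditioned on $S$ being independent; this is a product measure on the pairs not inside $S$. The subgraph $H$ of the input induced on $[h]$ has the corresponding marginal law $P_{[h]}$. For $G\sim P$, define
\[
q=\P[A(G)=S],\qquad f(H)=\P\big[A(G)=S\ \big|\ G\text{ induces }H\text{ on }[h]\big].
\]
Under $\G(n,p)$, symmetry shows that $S$ is independent and returned by $A$ with probability at least $\frac12\binom ns^{-1}$. Hence $q\ge1/(2X)$.

Let $\pi$ be the law of $G\sim P$ conditioned on $A(G)=S$. Then $\KL(\pi\|P)\le\log(1/q)$, and $\pi$ is invariant under permutations of the vertices outside $S$. We use Shearer's inequality in its relative entropy form, a consequence of the chain rule and convexity. It says that if $P$ is a product measure, and a random set of coordinates $J$ contains each coordinate with probability at most $\rho$, then
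\[
\E_J\KL(\pi_J\|P_J)\le\rho\KL(\pi\|P).
\]
Take $J$ to be the coordinates spanned by $S$ and $h-s$ other random vertices. Each coordinate is included with probability at most $h/n$, so invariance gives
\[
\KL(\pi_{[h]}\|P_{[h]})\le\frac{\eta^2}2\log\frac1q .
\]
The density of $\pi_{[h]}$ with respect to $P_{[h]}$ is $f/q$. By Jensen's inequality,
\[
\E f^{\eta/2}=q^{\eta/2}\,\E_{\pi_{[h]}}(f/q)^{\eta/2-1}\ge q^{\eta/2}e^{-\KL(\pi_{[h]}\|P_{[h]})}\ge q^{(1+\eta)\eta/2}.
\]
Now \eqref{eq:rh} shows that $U_\eta f(H)\ge q^{1+\eta}/n$ with probability at least $1-n^{-\eta/2}$.

A trial puts no edge inside $S$ with probability $(1-\eta p)^{\binom s2}\ge e^{-\eta ps^2}$. Given this, it returns $S$ with probability $U_\eta f(H)$. With high probability over the input, the trials are thus independent with at least $n$ expected successes, and so one of them succeeds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:search}]
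Let $p=d/n$. For $s=xs_0$, the bound $\binom ns\le(en/s)^s$ gives
\begin{equation}\label{eq:first}
\log\Big(\binom ns(1-p)^{\binom s2}\Big)\le\Big(x-\frac{x^2}2\Big)N+\frac nd+O(1).
\end{equation}
Assume $\epsilon<1$, and apply Lemma \ref{lem:list} with $s=\lceil cs_0\rceil$, $\eta=\epsilon/6$, and $C\ge8/\eta^2$. We have $ps^2\le4N$ for large $n$, and $n/d=N/\log^2d$. The number of calls is therefore at most $\exp((c-c^2/2+5\eta+o_d(1))N)$.

For each listed set, collect the vertices that have no neighbor in it. If there are at most $2K$ of them, search them exhaustively for an independent set of size $K$. This costs $4^Kn^{O(1)}=e^{o_d(1)N}$ per set.

For the set $S$, the collection contains the whole planted set. Because $S$ is determined by the planted set, the number of other vertices collected is binomial, with mean at most $n(1-p)^s\le n/d\le K/2$. The search therefore succeeds with high probability. Since $c-c^2/2=\frac12-\frac12(c-1)^2$, the running time is as claimed.
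\end{proof}

The same calculation justifies the benchmark in the introduction. By \eqref{eq:first}, the expected number of independent sets in $\G(n,d/n,K)$ is at most $2^K\exp((\frac12+o_d(1))N)$, and they can be listed with polynomial delay.

\subsection{Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:color}]
Decreasing $c$ only makes the coloring problem easier, so assume $c<2$. The condition on $c$ says that $c-c^2/2<b$. Let $3\epsilon$ be the difference. The largest class of a coloring with at most $d/(c\log d)$ colors is an independent set of size at least $cs_0$. Suppose such a coloring could be found in time $e^{\epsilon N}$ with probability $1/2$. Then Theorem \ref{thm:search} would solve the planted problem in time $e^{(b-\epsilon)N}$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Pass to complements, and apply Lemma \ref{lem:list} with $p=1/2$ and $s=\lceil c\log_2n\rceil$. Here
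\[
X\le n^{(c-c^2/2+o(1))\log_2n}\qquad\text{and}\qquad e^{\eta ps^2}\le n^{3\eta\log_2n},
\]
so a small $\eta$ gives the stated running time. Answer ``planted'' if, for some listed set, the vertices with no neighbor in it form an independent set of size $K$. In the planted case $S$ has this property with high probability, because $n2^{-s}\to0$. In the unplanted case, with high probability there is no independent set of size $K$.
\end{proof}

\end{document}
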